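# Corners and infinite length in finite time for initially stable Muskat interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Castro, Córdoba, Fefferman and Gancedo constructed a solution of the Muskat equation that starts as an analytic stable graph, turns over, and later is $C^3$ but not $C^4$. We show that such a solution can lose rectifiability. Its length tends to infinity in finite time, and it converges to a simple curve containing the graph of an almost nowhere differentiable function. We also show that every small Lipschitz deformation of a suitable overhanging arc is reached exactly from an analytic stable graph. In particular corners can form, with curvature blowing up at the rate $(T-t)^{-1}$.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Consider two fluids of equal viscosity in a porous medium, the heavier one below. They are separated by a curve $z=(z_1,z_2)$ such that $z(x,t)-(x,0)$ is $2\pi$-periodic in $x$. After rescaling time, the Muskat equation is

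$$
\partial_t z(x,t)=\int_{\mathbb T}\frac{\sin \Delta z_1}{\cosh \Delta z_2-\cos \Delta z_1}\,\Delta z'\,dw ,\qquad \Delta f=f(x,t)-f(w,t),\quad {}'=\partial_x. \tag{1}
$$

The *chord-arc condition* says that the denominator is at least $c|x-w|^2$ for $|x-w|\le\pi$. A solution is *analytic* if, on each compact time interval, it satisfies this condition uniformly and extends to a $C^1$ function on a complex strip, holomorphic in $x$. A curve is a *stable graph* if $z_1'>0$ everywhere.

A *turning solution* is an analytic solution $z^\circ$, defined for $t$ near $0$, such that

$$
\partial_xz^\circ_1(x,0)>0\ \ (x\in\mathbb T\setminus\{0\}),\qquad \partial_xz^\circ_1(0,0)=0,\qquad \partial_t\partial_xz^\circ_1(0,0)<0. \tag{2}
$$

### Previous results

Castro, Córdoba, Fefferman, Gancedo and López-Fernández [2] proved that turning solutions exist. By perturbing one, Castro, Córdoba, Fefferman and Gancedo [1] obtained an initially stable analytic solution that turns over and is later $C^3$ but not $C^4$. To my knowledge this has remained the strongest breakdown result for initially stable solutions of (1); see the accounts in [9, 13]. Its singular curve has bounded curvature.

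The related results are of a different kind.

- Overturned solutions can return to the stable regime [5].
- Shi [11] proved that sufficiently smooth solutions on an open time interval are analytic away from vertical tangents.
- Zlatoš [13] obtained singularities in the stable regime on the half-plane. They require contact with the bottom, and the slope stays bounded.
- Reversing time in a smoothing stable solution produces a singularity [12, 3], and applying this to [7, 8] produces corners. Such solutions are fully unstable from the outset.

### New results

Fix any turning solution $z^\circ$ and any sufficiently small $T>0$. Put $t_0=-T/4$ and $I=[-T,T]$. We will see that $\partial_xz_1^\circ(\cdot,T)<0$ on $I$, so $z^\circ(I,T)$ is an overhanging arc. All the solutions we construct have the following property.

> **(S)** $z$ is continuous on $\mathbb R\times[t_0,T]$ and is an analytic solution of (1) on $[t_0,T)$. It is a stable graph at time $t_0$, and it has turned over at time $T/2$, in the sense that $z_1'(0,T/2)<0$.

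Such a $z$ is the only analytic solution with its initial datum (Lemma 3).

**Theorem 1 (blow-up of length).** For every $\delta>0$ there is a solution $z$ with property (S) such that:

1. For every nondegenerate interval $J\subset I$,
$$\lim_{t\uparrow T}\int_J|z'(x,t)|\,dx=\infty .$$
2. The map $z(\cdot,T)$ is injective. The arc $z(I,T)$ is the graph, over the horizontal axis, of a continuous function that is non-differentiable almost everywhere. In particular it has no rectifiable subarc.
3. $|z-z^\circ|<\delta$ on $\mathbb R\times[t_0,T]$. At time $t_0$ this bound holds on a complex strip independent of $\delta$.

**Theorem 2 (prescribed singularities).** There are $\varepsilon_0,C>0$ with the following property. Let $g:\mathbb T\to\mathbb R^2$ be Lipschitz and supported in $I$, with $\|g'\|_\infty\le\varepsilon_0$. Then there is a solution $z$ with property (S) such that
$$z(\cdot,T)=z^\circ(\cdot,T)+g .$$
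It is uniformly chord-arc on $[t_0,T]$, and $\|\partial_x(z-z^\circ)\|_\infty\le C\|g'\|_\infty$. Its curvature is at most $C/(T-t)$ in absolute value. If $z(\cdot,T)$ has a corner, meaning one-sided derivatives with different directions, then the maximal absolute curvature is at least $c_g/(T-t)$ for $t$ near $T$, with $c_g>0$.

For example, take $g=(0,a\chi(x)|x|^r)$, where $\chi$ is a cutoff equal to $1$ near $0$ and $a\neq0$ is small. The choice $r=1$ gives a corner. A non-integer $r>1$ gives a curve of exact Hölder regularity $C^r$, and $r=7/2$ recovers the theorem of [1]. One can also prescribe a set of corners dense in $I$. For $g=(0,g_2)$ the final arc is a graph over the horizontal axis with the regularity of $g_2$, so no reparametrization removes these singularities.

As in [1], the singularities occur on the overturned part of the curve. We do not address the open question of breakdown within the stable regime.

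### Method

From [1] we take the idea of solving backward in time on a complex domain that pinches onto the real axis at time $T$. We also take from [1] the generalized Rayleigh–Taylor condition on the boundary of that domain.

We replace the $H^4$ energy estimates of [1] by two coupled maximum principles. The first acts on the real axis, in the spirit of [4]. The second acts on the complex boundary, where Hopf's lemma absorbs terms as large as the inverse width of the domain. Together they give a stability estimate in the scale-invariant Lipschitz norm.

In that estimate the permitted slope of the perturbation depends only on first derivatives of the background solution. It can therefore be iterated. Theorem 1 follows by an energy-increment argument of the type used in convex integration [6], in which every iterate is an exact analytic solution.

## 2. The backward equation in complex domains

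From now on the time variable is $s=T-t$. For $p\in\mathbb C^2$ let
$$Q(p)=\cosh p_2-\cos p_1,\qquad k(p)=-\frac{\sin p_1}{Q(p)} .$$
The norm on $\mathbb C^2$ is Hermitian, and $p\cdot q=p_1q_1+p_2q_2$. Throughout, $\zeta=x+iy$, the variable $w$ is **real** with $|x-w|\le\pi$, and
$$\tau=\zeta-w,\qquad \rho=|\tau|,\qquad \Delta f=f(\zeta)-f(w).$$
Curves and their perturbations are real on $\mathbb R$ and have the periodicity described above. Equation (1) becomes

$$
\partial_s z=\mathcal N(z):=\int_{\mathbb T}k(\Delta z)\,\Delta z'\,dw. \tag{3}
$$

The function $\mathcal Q(\tau,q)=\tau^{-2}Q(\tau q)$ is entire, with $\mathcal Q(0,q)=q\cdot q/2$. The function $\mathcal K(\tau,q)=\tau k(\tau q)$ is holomorphic where $\mathcal Q\ne0$, and

$$
\mathcal K(0,q)=-\frac{2q_1}{q\cdot q},\qquad (\nabla^jk)(\tau q)=\tau^{-1-j}\nabla_q^j\mathcal K(\tau,q). \tag{4}
$$

Let $D=\{(\zeta,s):|y|\le \ell(x,s),\ s\in J\}$, where $J$ is a compact interval and $\ell\ge0$ is continuous and periodic in $x$. A *solution on $D$* is a $C^1$ function on a neighbourhood of $D$ in $\mathbb C\times J$, holomorphic in $\zeta$, that satisfies (3) and

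$$
|Q(\Delta z)|\ge c\rho^2\qquad\text{for }(\zeta,s)\in D. \tag{CA}
$$

Condition (CA) says that $\mathcal Q(\tau,\Delta z/\tau)$ stays away from zero. It therefore persists on a neighbourhood of $D$, and the integrand in (3) is holomorphic in $\zeta$ there. Joining $\zeta$ to $w$ through $x$ shows that $|\Delta f|\le2\rho\sup|f'|$ on such domains.

**Lemma 3.** Let $\ell:\mathbb T\to(0,\infty)$ be Lipschitz. Suppose $z^0$ is holomorphic near $\{|y|\le\ell(x)\}$ and satisfies (CA) there. Then for some $r,s_0>0$ there is a solution on $\{|y|\le\ell(x)+r\}\times[-s_0,s_0]$ equal to $z^0$ at $s=0$. An analytic solution is determined by its value at any one time.

*Proof.* As in [2], we use the Nirenberg–Nishida theorem [10], in the following form. Let $(X_r)_{0<r\le r_0}$ be a decreasing scale of Banach spaces. Suppose that $F(0)\in X_{r_0}$ and that
$$\|F(\phi)-F(\psi)\|_{r'}\le C(r-r')^{-1}\|\phi-\psi\|_r\qquad(r'<r)$$
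on a ball of fixed radius about $0$ in $X_r$. Then the problem $\dot\phi=F(\phi)$, $\phi(0)=0$ has a unique solution that is $C^1$ with values in that ball for $|s|<a(r_0-r)$, for some $a>0$.

Let $X_r$ consist of the periodic holomorphic functions on $\{|y|<\ell+r\}$, with norm $\sup|\phi|+\sup|\phi'|$. Let $F(\phi)=\mathcal N(z^0+\phi)$. If $r_0$ and the ball are small, then $z=z^0+\phi$ satisfies (CA) uniformly.

By the maximum modulus principle it suffices to estimate $F(\phi)-F(\psi)$ and its derivative on $|y|=\ell+r'$. There $\rho\ge\min\ell$. So the integrand in (3) and its $\zeta$-derivative are smooth functions of $\Delta z,z'(\zeta),z'(w)$, and are affine in $z''(\zeta)$. Cauchy's estimate for the second derivatives gives the required inequality. Uniqueness follows by taking $\ell$ to be a small constant. ∎

For a solution $z$ define
$$V[z]=-\int_{\mathbb T}k(\Delta z)\,dw\quad(y>0),\qquad \sigma[z]=-\frac{2\pi z_1'}{z'\cdot z'} .$$
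For $y>0$ we have $\int_{\mathbb T}\cot(\tau/2)\,dw=-2\pi i$. Hence, near the real axis,
$$V=i\sigma-\int_{\mathbb T}\Big(k(\Delta z)-\frac{\sigma(\zeta)}{2\pi}\cot\frac\tau2\Big)dw .$$
By (4) this integrand has a removable singularity. So $V$ extends holomorphically across the real axis, continuously in $s$, and

$$
\operatorname{Im}V=\sigma\quad\text{on }\mathbb R. \tag{5}
$$

A *height function* is a $C^{1,1}$ function $h:\mathbb T\times[0,S]\to[0,\frac12]$ with $|h_x|\le\frac12$ whose zero set is exactly $P=I\times\{0\}$. Since $h\ge0$, we have $h_x^2\le2\|h_{xx}\|_\infty h$. For $0\le\kappa\le\frac12$ put
$$\Omega_\kappa(s)=\{|y|\le h(x,s)+\kappa\},\qquad D_\kappa=\{(\zeta,s):\zeta\in\Omega_\kappa(s),\ 0\le s\le S\},$$
and set
$$R[z]=\operatorname{Im}V[z]-h_x\operatorname{Re}V[z]-h_s .$$

**Definition.** A solution $Z$ on $D_0$ is *admissible* if $R[Z]>0$ wherever $y=h(x,s)$. It is *$\Lambda$-admissible* if, in addition,
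$$|Z'|\le\Lambda,\qquad Z_1'\le-1/\Lambda,\qquad R[Z]\ge1/\Lambda\qquad\text{on }P.$$

On $P$ we have $h_x=0$, $h_s\ge0$ and $R=\sigma-h_s$. So every admissible solution is $\Lambda$-admissible for some $\Lambda$.

We need the following form of Hopf's lemma.

**Lemma 4.** There is $c_0=c_0(h)>0$ with the following property. Let $\kappa>0$ and $K>1$, and let $v$ be $\mathbb C^2$-valued and holomorphic near $\Omega_\kappa(s)$. Suppose $|v|$ attains its maximum $M>0$ over $\Omega_\kappa(s)$ at a point $\zeta=x+iy$ of the upper boundary. If $|v|\le M/K$ on the real interval $[x-y,x+y]$, then
$$\partial_y\log|v|(\zeta)\ge\frac{c_0\log K}{y}.$$

*Proof.* Translate by $-x$ and dilate by $1/y$. The part of $\Omega_\kappa(s)$ above the interval becomes $U=\{|X|<1,\ 0<Y<L(X)\}$, where $L(0)=1$, $|L'|\le\frac12$ and $|L''|\le\|h_{xx}\|_\infty$.

Let $\omega$ be the harmonic measure of the base of $U$. Since $\log|v|$ is subharmonic, $\log(|v|/M)\le-\omega\log K$ in $U$.

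The domain $U$ contains $(-1,1)\times(0,\frac12)$, so $\omega(i/4)$ is at least an absolute constant. It also contains a disc tangent to $\partial U$ at $i$, with radius depending only on $h$. A Harnack chain bounds $\omega$ from below at the centre of this disc. Harnack's inequality in the disc then gives $\omega(i-ir)\ge c_0r$ for small $r>0$. Let $r\to0$ and undo the scaling. ∎

## 3. Stability in the Lipschitz norm

**Proposition 5.** Fix a height function $h$ and a number $\Lambda$. There is $\varepsilon=\varepsilon(h,\Lambda)>0$ such that every $\Lambda$-admissible $Z$ has constants $\eta,\kappa_0,C>0$ with the following property.

Let $0<\kappa\le\kappa_0$, and let $u_0$ be entire and periodic with
$$\sup_{\Omega_\kappa(0)}|u_0'|\le\varepsilon,\qquad \sup_{\Omega_\kappa(0)}|u_0|\le\eta .$$
Then there is a solution $z=Z+u$ on $D_\kappa$ with $u(\cdot,0)=u_0$. It is admissible, it satisfies (CA) with constant $1/C$, and

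$$
\sup_{D_\kappa}|\partial_\zeta^ju|\le C\sup_{\Omega_\kappa(0)}|\partial_\zeta^ju_0|,\qquad j=0,1. \tag{6}
$$

Theorem 2 relies on the uniformity in $\kappa$. Theorem 1 relies on the fact that $\varepsilon$ depends on $Z$ only through $\Lambda$.

*Proof.* Constants with a subscript $*$ depend only on $h$ and $\Lambda$. Other constants may depend on $Z$. No constant in Steps 1–6 depends on $\kappa$ or $u_0$, and none deteriorates when $\kappa_0$ or the number $\eta_1$ below is decreased. Take $\kappa_0$ so small that $Z$ is a solution on $D_{\kappa_0}$.

In Steps 1–6, $z=Z+u$ is a solution on $D_\kappa\cap\{s\le s_1\}$. Write
$$v_j=\partial_\zeta^ju,\qquad M_j(s)=\max_{\Omega_\kappa(s)}|v_j|,\qquad m_j(s)=\max_{\mathbb R}|v_j|\qquad(j=0,1).$$
We assume that

$$
M_0\le\eta_1,\qquad M_1\le\varepsilon_*\qquad\text{on }[0,s_1], \tag{B}
$$

where $\varepsilon_*\le1$ and $\eta_1$ are small constants chosen below.

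**Step 1: kernel bounds.** Let $E=\{e\in\mathbb R^2:|e|\le\Lambda,\ e_1\le-1/\Lambda\}$. For $e\in E$, homogeneity gives
$$-\nabla_q\mathcal K(0,e)\cdot e=\mathcal K(0,e)\ge2\Lambda^{-3}.$$
By compactness there is $r_*\in(0,1)$ such that, whenever $e\in E$ and $|\tau|,|q-e|,|\tilde e-e|\le r_*$,
$$|\mathcal Q(\tau,q)|\ge c_*,\qquad |\nabla^j_q\mathcal K(\tau,q)|\le C_*\ \ (j\le2),\qquad -\operatorname{Re}\big(\nabla_q\mathcal K(\tau,q)\cdot\tilde e\big)\ge c_* .$$
We require $\varepsilon_*\le r_*/4$.

The sets $\{h\le d\}$ shrink to $P$ as $d\to0$. So we can fix $d\in(0,r_*/3]$, depending on $Z$, such that whenever $h(x,s)\le d$:

- there is $e\in E$ with $|Z'(\xi,s)-e|\le r_*/2$ for all complex $\xi$ with $|\xi-x|\le2d$;
- $R[Z](x+iy,s)\ge1/(2\Lambda)$ for $0\le y\le2d$.

Take $\kappa_0\le d$ so small that also $R[Z]\ge c$ for $h\le y\le h+\kappa_0$.

Call a pair $(\zeta,w)$ with $\zeta\in\Omega_\kappa(s)$ a *core pair* if $h(x,s)\le d$ and $|x-w|\le d$. For $0\le\theta\le1$ put $q_\theta=(\Delta Z+\theta\Delta u)/\tau$. For a core pair, $|\tau|$, $|q_\theta-e|$ and $|z'(w)-e|$ are all at most $r_*$.

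For any other pair we have $|\Delta u|\le16\eta_1\rho/d$. This is clear if $\rho\ge d/8$. If $\rho<d/8$, then $h(x,s)>d$, so $\Omega_\kappa(s)$ contains the disc of radius $d/2$ about $x$, and Cauchy's estimate applies. Thus, for small $\eta_1$, the point $(\tau,q_\theta)$ stays in a compact set on which $\mathcal Q\neq0$.

It follows that $z$ satisfies (CA) uniformly. By (4),

$$
|\nabla^jk(\Delta Z+\theta\Delta u)|\le C\rho^{-1-j}\quad(j\le2),\qquad\text{with }C_*\text{ in place of }C\text{ for core pairs}. \tag{7}
$$

Write $\mathsf k=k(\Delta z)$. Since $\partial_w\mathsf k=-\nabla k(\Delta z)\cdot z'(w)$, we also have

$$
\partial_w\mathsf k\ge c_*\rho^{-2}\qquad\text{for core pairs with }\zeta\text{ real}. \tag{8}
$$

**Step 2: the sign of $R$ persists.** Let $\zeta\in\Omega_\kappa(s)$ with $y>0$ and $y\ge h(x,s)$. Put $G=k(\Delta z)-k(\Delta Z)$, so that $V[z]-V[Z]=-\int G\,dw$. Pairs that are not core pairs now have $\rho>d$, and they contribute at most $C\eta_1$.

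For core pairs, (7) gives $|G|\le C_*\varepsilon_*/\rho$. It also gives $|\partial_\zeta G|\le C_*\varepsilon_*/\rho^2$, because
$$\partial_\zeta G=\nabla k(\Delta z)\cdot u'(\zeta)+\big(\nabla k(\Delta z)-\nabla k(\Delta Z)\big)\cdot Z'(\zeta).$$
These bounds hold along the segment from $x$ to $\zeta$, and $G$ is real when $y=0$. Hence
$$|\operatorname{Im}G|\le C_*\varepsilon_*\min\{1/y,\ y/|x-w|^2\}.$$
The core pairs therefore contribute at most $C_*\varepsilon_*$ to the imaginary part of $V[z]-V[Z]$, and at most $C_*\varepsilon_*(1+|\log y|)$ to its real part. Since $|h_x|\le C_*\sqrt y$, we obtain
$$|R[z]-R[Z]|\le C_*\varepsilon_*\mathbf 1_{\{h\le d\}}+C\eta_1 .$$
Choose $\varepsilon_*$ with $C_*\varepsilon_*\le1/(8\Lambda)$, and then take $\eta_1$ small. For $h\le y\le h+\kappa$ we get

$$
R[z]\ge c,\qquad\text{and}\qquad R[z]\ge\frac1{4\Lambda}\ \text{ where }h\le d. \tag{9}
$$

Points with $y=0$ are included by continuity.

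**Step 3: equations for $v_0$ and $v_1$.** Subtract the equations for $z$ and $Z$. To differentiate, apply $\partial_\zeta+\partial_w$ under the integral sign, which periodicity permits. This gives

$$
\partial_sv_j=\int\mathsf k\,\Delta v_j'\,dw+\int G_j\,dw , \tag{10}
$$

where $G_0=G\,\Delta Z'$ and
$$
\begin{aligned}
G_1={}&(\nabla k(\Delta z)\cdot\Delta v_1)\Delta v_1+(\nabla k(\Delta z)\cdot\Delta Z')\Delta v_1+(\nabla k(\Delta z)\cdot\Delta v_1)\Delta Z'\\
&+\big((\nabla k(\Delta z)-\nabla k(\Delta Z))\cdot\Delta Z'\big)\Delta Z'+G\,\Delta Z''.
\end{aligned}
$$
We have $|\Delta Z'|+|\Delta Z''|\le C\rho$ and $|\Delta u|\le2M_1\rho$. So (7) yields

$$
|G_j|\le j\,|\nabla k(\Delta z)|\,|\Delta v_j|^2+C\frac{|\Delta v_j|}{\rho}+CM_j,\qquad j=0,1. \tag{11}
$$

**Step 4: maxima on the real axis.** Write $v=v_j$, and let $x$ be a real point with $|v(x)|=m_j(s)$. Then $v(x)\cdot v'(x)=0$. The function
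$$\psi(w)=v(x)\cdot\Delta v=\tfrac12\big(|v(x)|^2-|v(w)|^2\big)+\tfrac12|\Delta v|^2\ \ge\ \tfrac12|\Delta v|^2$$
vanishes to second order at $w=x$. Integration by parts in (10) gives
$$\tfrac12\partial_s|v|^2(x)=-\int(\partial_w\mathsf k)\,\psi\,dw+v(x)\cdot\int G_j\,dw .$$

Suppose first that $h(x,s)>d$. Cauchy's estimates give $\psi\le CM_j^2\rho^2$ and $|\Delta v|\le CM_j\rho$. So the right side is at most $CM_j^2$.

Suppose instead that $h(x,s)\le d$. The region $\rho>d$ contributes at most $CM_j^2$. By (8) and (11), the region $\rho\le d$ contributes at most
$$\int_{\rho\le d}\Big[\Big(-\frac{c_*}2+C_*\varepsilon_*\Big)\frac{|\Delta v|^2}{\rho^2}+CM_j\frac{|\Delta v|}{\rho}+CM_j^2\Big]dw .$$
Our last requirement on $\varepsilon_*$ is that $C_*\varepsilon_*\le c_*/4$ here. Young's inequality then bounds this integral by $CM_j^2$.

The function $m_j^2$ is Lipschitz, and for almost every $s$ its derivative equals $\partial_s|v|^2$ at a maximum point. Therefore

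$$
m_j(s)^2\le M_j(0)^2+C_1\int_0^sM_j(s')^2\,ds'. \tag{12}
$$

**Step 5: maxima on the complex boundary.** By the maximum principle and reflection symmetry, $M_j(s)$ is attained at a point $\zeta=x+iy$ with $y=h(x,s)+\kappa$. Suppose $M_j(s)>0$. At this point, integration by parts turns (10) into
$$\partial_sv+V[z]\,v'=F,\qquad F=\int(\partial_w\mathsf k)\,v(w)\,dw+\int G_j\,dw .$$
By (7) and (11), $|F|\le CM_j/y$. If $h(x,s)\le d$, we have the more precise bound
$$|F|\le M_j\Big(\frac{C_*}y+C(1+|\log y|)\Big).$$
Take $d_1\in(0,d]$ small and $\kappa_0\le d_1$. Then $|F|\le(C_*+1)M_j/y$ whenever $h(x,s)\le d_1$.

Let $\phi=\log|v|$. At $\zeta$ we have
$$\phi_s+\operatorname{Re}V\,\phi_x+\operatorname{Im}V\,\phi_y\le|F|/M_j .$$
The tangential derivative of $\phi$ vanishes there, so $\phi_x=-h_x\phi_y$. Hence
$$\frac d{ds}\phi\big(x+i(h(x,s)+\kappa),s\big)=\phi_s+h_s\phi_y\le\frac{|F|}{M_j}-R[z]\,\phi_y .$$
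If $|v|\le M_j/K$ on $[x-y,x+y]$, then Lemma 4 and (9) bound the right side by $(C-cc_0\log K)/y$. When $h(x,s)\le d_1$, they bound it by $\big(C_*+1-c_0\log K/(4\Lambda)\big)/y$. Both bounds are negative for large $K$.

So there are constants $K,K_*\ge2$, with $K_*$ independent of $d_1$, for which the following holds.

> **(H)** If $s>0$ and $|v_j|\le M_j(s)/K$ on $[x-y,x+y]$, then $M_j(s')>M_j(s)$ for some $s'<s$. If $h(x,s)\le d_1$, the same is true with $K_*$ in place of $K$.

**Step 6: closing the estimates.** Given $s$, apply (H) at a time where $M_j$ attains its maximum over $[0,s]$. This gives
$$M_j(s)\le\max\Big\{M_j(0),\ K\max_{[0,s]}m_j\Big\}.$$
Together with (12) and Gronwall's inequality, this yields

$$
M_j(s)\le Ke^{C_1K^2S/2}M_j(0). \tag{13}
$$

We now show that both inequalities in (B) are strict. Set
$$\varepsilon=\frac{\varepsilon_*}{2K_*},$$
which depends only on $h$ and $\Lambda$. Since $h>0$ for $s>0$, we may choose $d_1$ so small that $h(x,s)\le d_1$ implies $C_1\varepsilon_*^2s\le3\varepsilon^2$. Then decrease $\eta_1$ so that $4\eta_1/d_1\le\varepsilon_*/K$.

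Suppose that $M_1(s)=\varepsilon_*$ for some $s$. Then $s>0$. Let $\zeta$ be a corresponding point of the upper boundary.

- If $h(x,s)\le d_1$, then (12) gives $m_1(s)\le2\varepsilon=M_1(s)/K_*$.
- If $h(x,s)>d_1$, then each point of $[x-y,x+y]$ is the centre of a disc of radius $y/4$ inside $\Omega_\kappa(s)$. On that interval, Cauchy's estimate gives $|v_1|\le4\eta_1/d_1\le M_1(s)/K$.

In both cases (H) contradicts (B). Hence $M_1<\varepsilon_*$. Finally, choose $\eta$ so small that (13) gives $M_0\le\eta_1/2$.

**Step 7: existence.** Step 1 at $s=0$ and Lemma 3 give a solution satisfying (B) for a short time. Let $\hat s\le S$ be the supremum of the times $s_1$ up to which such a solution exists. In this step constants may depend on $\kappa$.

On $\partial\Omega_\kappa(s)$ we have $\rho\ge\kappa$. So $\partial_sz$ is bounded there, and hence in all of $\Omega_\kappa(s)$. Thus $z$ is Lipschitz and extends continuously to time $\hat s$, where it still satisfies (CA). By Cauchy's estimates it is an analytic solution on $[0,\hat s]$.

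We claim that $z(\cdot,\hat s)$ extends holomorphically across each point $\zeta_0$ of the upper boundary. Put $p_0=z(\zeta_0,\hat s)$. For $(p,s)$ near $(p_0,\hat s)$ with $s\le\hat s$, the functions
$$A(p,s)=-\int k(p-z(w,s))\,dw,\qquad B(p,s)=-\int k(p-z(w,s))\,z'(w,s)\,dw$$
are continuous, and holomorphic in $p$. Near $(\zeta_0,\hat s)$ the equation reads
$$\partial_sz+A(z,s)z'=B(z,s).$$

Solve the characteristic system $\dot\zeta=A(p,s)$, $\dot p=B(p,s)$ with value $(\zeta_0,p_0)$ at time $\hat s$. By (9) and continuity, the derivative of $\operatorname{Im}\zeta(s)-h(\operatorname{Re}\zeta(s),s)$ at $\hat s$ is positive. So $\zeta(s)$ is interior to $\Omega_\kappa(s)$ for $s$ slightly less than $\hat s$. Because $z'$ is bounded, the error $\mathcal E(s)=z(\zeta(s),s)-p(s)$ satisfies $|\dot{\mathcal E}|\le C|\mathcal E|$. It vanishes at $\hat s$, hence identically.

Fix $s_2<\hat s$ close to $\hat s$. For $\xi$ near $\zeta(s_2)$, let $(X(\xi,s),Y(\xi,s))$ solve the characteristic system with value $(\xi,z(\xi,s_2))$ at time $s_2$. These functions are holomorphic in $\xi$. The bound on $z'$ gives $\partial_\xi X=1+O(\hat s-s_2)$. Hence, for $s_2\le s\le\hat s$, the function $\tilde z=Y\circ X^{-1}$ is holomorphic on a small square of fixed size centred at $\zeta(s)$.

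For each $s<\hat s$, characteristics close enough to $\zeta(\cdot)$ stay in the interior during $[s_2,s]$. The same error estimate then shows that $\tilde z=z$ near $\zeta(s)$. Since $|h_x|\le\frac12$, the square meets the interior of $\Omega_\kappa(s)$ in a connected set, so $\tilde z=z$ on that set. Letting $s\uparrow\hat s$ proves the claim.

By reflection and the identity theorem, $z(\cdot,\hat s)$ is holomorphic near $\Omega_\kappa(\hat s)$. Lemma 3 gives a solution on a larger domain for $s$ near $\hat s$. By uniqueness it agrees with $z$ for $s\le\hat s$. By Step 6, the inequalities (B) are strict at $\hat s$. Therefore $\hat s=S$, and $z$ is a solution on $D_\kappa$. Admissibility follows from (9), and (6) follows from (13). ∎

To apply Proposition 5 we regularize with a Gaussian. For a periodic Lipschitz function $g$ supported in $I+2\pi\mathbb Z$, put
$$g_\kappa(\zeta)=\frac1{\kappa\sqrt\pi}\int_{\mathbb R}e^{-(\zeta-\xi)^2/\kappa^2}g(\xi)\,d\xi .$$
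If $\xi\in\operatorname{supp}g$ and $\zeta\in\Omega_\kappa(0)$, then $|y|\le\kappa+|x-\xi|/2$, because $h(\xi,0)=0$. Hence $y^2-(x-\xi)^2\le2\kappa^2-(x-\xi)^2/2$. Since $e^2\sqrt2<11$, this gives

$$
\sup_{\Omega_\kappa(0)}|\partial_\zeta^jg_\kappa|\le11\,\|\partial_x^jg\|_\infty,\qquad j=0,1. \tag{14}
$$

As $\kappa\to0$, $g_\kappa\to g$ uniformly on $\mathbb R$. The convergence is in $C^1$ if $g\in C^1$.

## 4. Turning solutions are admissible

For completeness we first recall why turning solutions exist, following [2]. Take $z_1=x-\sin x$, and take $z_2$ odd and periodic with $z_2'(0)>0$. This curve is chord-arc. Differentiating (1) at $x=0$ gives
$$\partial_tz_1'(0)=2z_2'(0)\int_0^\pi\frac{\sin z_1\,\sinh z_2}{Q(z)^2}\,z_1'\,dw .$$
Let $z_2=b\varphi_1-\varphi_2$, with $\varphi_1,\varphi_2$ smooth, odd and periodic. On $[0,\pi]$, let them be positive on $(0,1)$ and $(2,3)$ respectively and zero elsewhere, with $\varphi_1'(0)>0$.

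The integral over $(2,3)$ is negative and independent of $b$. On $(0,1)$ the integrand is bounded uniformly in $b\ge1$, since near $0$ it is $O(w^5|z_2|^{-3})$, and it tends to $0$ pointwise as $b\to\infty$. So the whole integral is negative for large $b$. It remains negative when $z_2$ is replaced by a $C^1$-close odd trigonometric polynomial. Lemma 3 then gives a solution satisfying (2).

Now fix any turning solution $z^\circ$. Put $S=5T/4$ and $Z^\circ(\zeta,s)=z^\circ(\zeta,T-s)$, so that $s=S$ corresponds to $t=t_0$.

**Lemma 6.** For all small $T>0$, the solution $z^\circ$ has property (S), and $\partial_xz_1^\circ(\cdot,T)<0$ on $I$. Moreover, $Z^\circ$ is admissible for each of the following:

- a height function $H$ with $H\ge cs$;
- a height function $h$ with $h_s=0$ on $P$.

*Proof.* We use the variable $t\in[-T/4,T]$ and take $|x|\le\pi$. By (2), the function $\sigma=\sigma[z^\circ]$ satisfies $\sigma=\sigma_x=0$ and $\sigma_t=:2\lambda>0$ at $(0,0)$. By Taylor's theorem and (5), there is $C_0$ independent of $T$ such that, for small $y\ge0$,

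$$
\sigma(x,t)\ge2\lambda t-C_0(x^2+t^2),\qquad \operatorname{Im}V\ge\sigma(x,t)-C_0y,\qquad|\operatorname{Re}V|\le C_0 . \tag{15}
$$

In particular $\sigma>0$ at $(0,T/2)$ and on $I\times\{T\}$, so $\partial_xz^\circ_1<0$ at these points. For $x$ near $0$, (2) gives $\partial_xz_1^\circ(x,t_0)>\partial_xz_1^\circ(x,0)\ge0$. For the remaining $x$, continuity gives $\partial_xz_1^\circ(x,t_0)>0$. This proves the first sentence of the lemma.

Let $\beta(x)=\big(|\sin\frac x2|-\sin\frac T2\big)_+^2$. This function is $C^{1,1}$, vanishes exactly on $I$, and satisfies $|\beta'|\le\sqrt\beta$ and $x^2\le20\beta+5T^2$. With $L=20C_0+2$, define
$$H=\lambda(T-t)(t+T/2)+L(t+T)\beta(x).$$
For small $T$ this is a height function, and $H\ge\lambda Ts/4$. Since $H_t=\lambda(T/2-2t)+L\beta$, we have
$$\sigma+H_t\ge\tfrac12\lambda T+2\beta-6C_0T^2,\qquad H\le\lambda T^2+2LT\beta,\qquad C_0|H_x|\le\beta+C_0^2L^2T^2 .$$
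So, for small $T$,
$$R_1:=\sigma-C_0H+H_t-C_0|H_x|\ge\lambda T/4 .$$
By (15), $R[Z^\circ]\ge R_1$ on $y=H$. This proves admissibility for $H$.

Next let $h=H^2/(H+\nu)$ with $\nu>0$. Then $0\le h\le H$ and $\nabla h=\theta\nabla H$, where $\theta=1-\nu^2/(H+\nu)^2\in[0,1]$. So $h$ is a height function with $h_s=0$ on $P$. For this height function, (15) gives
$$R[Z^\circ]\ge\theta R_1+(1-\theta)(\sigma-C_0H)\qquad\text{on }y=h.$$
On a neighbourhood of $P$ independent of $\nu$, both $R_1$ and $\sigma-C_0H$ are positive. Outside that neighbourhood, $\theta\to1$ uniformly as $\nu\to0$. So $Z^\circ$ is admissible for $h$ when $\nu$ is small. ∎

## 5. Proof of Theorem 2

**Construction.** Use the height function $H$. We have $\|g\|_\infty\le\pi\|g'\|_\infty$. So, if $\varepsilon_0$ is small, (14) allows us to apply Proposition 5 to $Z^\circ$ and $u_0=g_\kappa$ for all small $\kappa$. We obtain solutions $z^\kappa$ that satisfy (CA) uniformly, with
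$$|z^\kappa-Z^\circ|+|\partial_\zeta(z^\kappa-Z^\circ)|\le C\|g'\|_\infty\qquad\text{on }D_0 .$$
The domain $D_0$ contains $\{|y|\le cs\}$, so $|\partial_x^2z^\kappa|\le C/s$ on the real axis. Equation (3) then gives, on the real axis,
$$|\partial_sz^\kappa|\le C\int\rho^{-1}\min\{1,\rho/s\}\,dw\le C\log(2+1/s).$$
This bound is integrable at $s=0$. By the Arzelà–Ascoli theorem, a subsequence converges uniformly on $\mathbb R\times[0,S]$ to a limit $z$ with $z(\cdot,0)=Z^\circ(\cdot,0)+g$.

By the three-lines theorem and Cauchy's estimates, the subsequence and its $\zeta$-derivatives converge locally uniformly in $\{|y|<cs\}$. So $z$ is an analytic solution for $s>0$, and it inherits all the bounds above. For small $\varepsilon_0$, the bound on $\partial_x(z-Z^\circ)$ and Lemma 6 give (S). The bounds $|z''|\le C/s$ and $|z'|\ge c$ give the upper bound on the curvature.

**The lower bound at a corner.** On the real axis write $\partial_sz+bz'=W$, where
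$$b=-\,\mathrm{p.v.}\!\int k(\Delta z)\,dw,\qquad W=-\,\mathrm{p.v.}\!\int k(\Delta z)\,z'(w)\,dw .$$
By (4), each integrand has the form $\Phi(x,w)/(x-w)$ with $|\Phi|\le C$ and $|\partial_w\Phi|\le C/s$. The $x$-derivative of each integrand is $O(\rho^{-2})$. For $r\ge s$, the principal value over $|x-w|\le r$ is therefore $O(\log(2+r/s))$. In particular $|b|+|W|\le C\log(2+1/s)$. Splitting the integrals at distance $2\max\{s,|x-\tilde x|\}$ from $x$ gives

$$
|b(x)-b(\tilde x)|+|W(x)-W(\tilde x)|\le C\log\big(2+|x-\tilde x|/s\big). \tag{16}
$$

Suppose the curve at $s=0$ has one-sided derivatives $e_\pm$ at a point $a$, making an angle $\vartheta>0$. Fix a large number $\Gamma$, and let $s_1>0$ be small. Let $x_-(s),x_0(s),x_+(s)$ solve $\dot x=b(x,s)$, starting from $a-\Gamma s_1$, $a$ and $a+\Gamma s_1$ respectively. These trajectories exist by Carathéodory's theorem, and along them $\frac d{ds}z=W$.

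As long as $|x_\pm-x_0|\le2\Gamma s_1$ and $s\le s_1$, (16) shows that $x_\pm-x_0$ and $z(x_\pm)-z(x_0)$ change by at most
$$C\int_0^{s_1}\log(2+2\Gamma s_1/s)\,ds\le Cs_1\log\Gamma .$$
For large $\Gamma$, the condition $|x_\pm-x_0|\le2\Gamma s_1$ therefore persists up to time $s_1$. At that time,
$$z(x_\pm)-z(x_0)=\pm\Gamma s_1\big(e_\pm+O(\Gamma^{-1}\log\Gamma)+o(1)\big)\qquad(s_1\to0).$$
So two consecutive chords of an arc of length at most $C\Gamma s_1$ make an angle of at least $\vartheta/2$. The total absolute curvature of that arc is then at least $\vartheta/2$. Hence the absolute curvature is at least $c_g/s_1$ at some point. ∎

## 6. Proof of Theorem 1

Use the height function $h$ of Lemma 6, and write $\|\cdot\|$ for the supremum norm on $D_0$. Let $\mathcal A$ be the set of admissible solutions $z$ with $z_1(\cdot,0)=Z_1^\circ(\cdot,0)$. For $z\in\mathcal A$ put $f_z=z_2(\cdot,0)$.

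Since $h_s=0$ on $P$, we have $R[z]=2\pi|z_1'|/|z'|^2$ there. Consequently, for each $\mu$, all $z\in\mathcal A$ with $\max_I|f_z'|\le\mu$ are $\Lambda$-admissible with one and the same $\Lambda=\Lambda(\mu)$.

**Lemma 7.** Let $Z\in\mathcal A$, $\mu>\max_I|f_Z'|$ and $\gamma>0$. Then there is $z\in\mathcal A$ with
$$\|z-Z\|<\gamma,\qquad\int_I\big(\mu^2-(f_z')^2\big)^2dx<\gamma .$$

*Proof.* Let
$$\mathcal B=\{z\in\mathcal A:\ \|z-Z\|<\gamma,\ \max_I|f_z'|<\mu\}.$$
This set contains $Z$. Proposition 5 applies to every element of $\mathcal B$ with the same $\varepsilon=\varepsilon(h,\Lambda(\mu))$. Fix $a>0$ with $a\mu^2\le\varepsilon/22$ and $4a\mu\le1$.

Suppose the integral in the statement is at least $\gamma$ for every $z\in\mathcal B$. Take any $z\in\mathcal B$ and write $f=f_z$. Choose a smooth cutoff $0\le\chi\le1$ supported in $I$ so that
$$\psi=a\chi\big(\mu^2-(f')^2\big)\qquad\text{satisfies}\qquad\int_I\psi^2\ge a^2\gamma/2 .$$
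On $I$ we have $0\le\psi\le\min\{\varepsilon/22,\ (\mu-|f'|)/2\}$.

Put $g=N^{-1}\psi\sin Nx$, with $N$ a large integer. Then $g=O(1/N)$ and $g'=\psi\cos Nx+O(1/N)$. By the Riemann–Lebesgue lemma,
$$\int_I(f'+g')^2\longrightarrow\int_I(f')^2+\frac12\int_I\psi^2\qquad(N\to\infty).$$
Let $\eta$ and $C$ be the constants that Proposition 5 assigns to $z$. For large $N$ we have
$$11\|g'\|_\infty\le\varepsilon,\qquad11\|g\|_\infty\le\eta,\qquad11C\|g\|_\infty<\gamma-\|z-Z\|,$$
and also
$$\max_I|f'+g'|<\mu,\qquad\int_I(f'+g')^2>\int_I(f')^2+\frac{a^2\gamma}5 .$$
Fix such an $N$. For small $\kappa$, the last two inequalities also hold with $g_\kappa$ in place of $g$.

By (14), Proposition 5 applies to the background $z$ and the perturbation $u_0=(0,g_\kappa)$. It produces $\tilde z\in\mathcal B$ with
$$\int_I(f_{\tilde z}')^2>\int_I(f_z')^2+\frac{a^2\gamma}5 .$$
The increment does not depend on $z$. Repeating the step contradicts the bound $\int_I(f_z')^2\le\mu^2|I|$ on $\mathcal B$. ∎

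**The iteration.** We construct $z^n\in\mathcal A$ and numbers $\delta_n>0$ with
$$\|z^n-z^{n-1}\|\le\delta_{n-1}/2,\qquad\delta_n\le\delta_{n-1}/2 .$$
Start with $z^0=Z^\circ$. Choose $\delta_0<\delta$ so small that the two sign conditions in (S) survive every holomorphic perturbation of norm at most $\delta_0$. This is possible by Cauchy's estimate, because $h>0$ for $s>0$.

Given $z^{n-1}$ and $\delta_{n-1}$, apply Lemma 7 with a sufficiently large $\mu\ge2(n+1)$ and a sufficiently small $\gamma\le\delta_{n-1}/2$. By Chebyshev's inequality we obtain $z^n\in\mathcal A$ such that $f_n=f_{z^n}$ satisfies $|f_n'|>n+1$ on $I\setminus E_n$, for a set $E_n$ of measure less than $2^{-n}$. Since $f_n'$ is uniformly continuous, there is $r_n\in(0,1/n)$ such that

$$
|f_n(x+r_n)-f_n(x)|\ge nr_n\qquad\text{for }x\in I\setminus E_n. \tag{17}
$$

Now choose $\delta_n\le\min\{\delta_{n-1}/2,\ r_n\}$ so small that the following two conditions hold.

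- **(a)** $3\delta_n<\inf\{|z^n(x,0)-z^n(\tilde x,0)|:\ x,\tilde x\in\mathbb R,\ |x-\tilde x|\ge1/n\}$.
- **(b)** All holomorphic curves within $\delta_n$ of $z^n$ in $\|\cdot\|$ satisfy (CA) for $s\in[S/n,S]$, with a common constant and on a common strip.

The infimum in (a) is positive by the chord-arc condition for $z^n$. Condition (b) can be met by Cauchy's estimate, since $D_0$ contains a strip over $[S/n,S]$.

**The limit.** The sequence $z^n$ converges uniformly on $D_0$ to a continuous function $z$. Both $z$ and all $z^m$ with $m\ge n$ lie within $\delta_n$ of $z^n$. By (b) and Cauchy's estimates we may pass to the limit in (3) on a strip over each interval $[S/n,S]$. So $z$ is an analytic solution for $s>0$. The choice of $\delta_0$ gives (S) and assertion 3. By (a), $z(\cdot,0)$ is injective.

Let $f=z_2(\cdot,0)$. By (17) and $\delta_n\le r_n$,
$$|f(x+r_n)-f(x)|\ge(n-2)r_n\qquad\text{for }x\in I\setminus E_n .$$
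By the Borel–Cantelli lemma, almost every $x\in I$ lies in only finitely many of the sets $E_n$. At such a point $f$ has unbounded difference quotients, so it is not differentiable there. By Lebesgue's differentiation theorem for functions of bounded variation, $f$ has infinite variation on every nondegenerate interval $J\subset I$. Since $z_1(\cdot,0)=Z_1^\circ(\cdot,0)$ is an analytic diffeomorphism of $I$ onto its image, assertion 2 follows.

Finally, length is lower semicontinuous under uniform convergence, and $z(\cdot,s)\to z(\cdot,0)$ uniformly as $s\downarrow0$. Hence
$$\liminf_{s\downarrow0}\int_J|z'(x,s)|\,dx\ \ge\ \operatorname{Var}_Jf=\infty .$$
Returning to the variable $t=T-s$ gives assertion 1. ∎
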